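\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\En}{\mathscr E}
\newcommand{\Di}{\mathscr D}
\newcommand{\M}{\mathcal M}

\begin{document}

\noindent{\LARGE\bf The planar Navier--Stokes--Maxwell system\\[.2em]
in the energy space}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\noindent{\it Abstract.}
An incompressible viscous fluid coupled to the full Maxwell equations through
Ohm's law is considered in two space dimensions. For all initial data of finite
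energy, a global weak solution is shown to exist, to be unique in the Leray
class, and to satisfy the energy equality. Neither smallness nor additional
regularity of the electromagnetic field is assumed. The proof rests on an
a-priori estimate for the velocity and the dissipation along light rays. It
justifies a chain rule, by which Galerkin approximations converge strongly.
Existence is also obtained when the conductivity depends on a temperature driven
by Joule and viscous heating.}

\section{Introduction}

{\it Electrically conducting fluids} are usually described by
magnetohydrodynamics, where the displacement current is neglected and the
magnetic field diffuses. If that current is retained, one arrives at the
{\it Navier--Stokes--Maxwell system}, which also arises as a hydrodynamic limit
of kinetic plasma models \cite{ASR}. Its energy balance is as simple as that of
the Navier--Stokes equations. The field, however, now solves a hyperbolic system
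and is not smoothed. The Lorentz force $j\times B$ is then a product of two
factors which the energy bounds only in $L^2$, and Leray's compactness argument
breaks down.

This paper addresses the resulting question in the plane: does every initial
state of finite energy give rise to a global weak solution? We show that it
does, and that the solution is unique.

Our strategy is taken from the work of Roub\'\i\v cek and Stefanelli on finite
thermoelastoplasticity \cite{RS}. They pass to the limit in a quantity quadratic
in a dissipative rate in three steps. An estimate beyond the energy first
places the critical force in duality with the rate. This justifies a {\it chain
rule} for the weak limit. The {\it strong monotonicity} of the dissipation then
turns weak into strong convergence of the rate. Since temperature enters only
through the dissipation, the heat equation can be coupled afterwards by
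$L^1$-theory. We follow these steps with the current $j$ in the role of the
plastic rate, Ohm's law in the role of the flow rule, and the Lorentz force as
the critical force.

In \cite{RS}, the additional estimate comes from comparison in the flow rule.
Here it needs a new idea. A high-frequency wave travels along a light ray
$\gamma$ and can be amplified by the fluid velocity that it meets. The
$H^1$-bound just fails to control the velocity on $\gamma$. But a wave which
stays near $\gamma$ drags the fluid towards the velocity $\dot\gamma$, and all
other waves leave $\gamma$ quickly. We express this by an energy estimate in the
frame moving with $\gamma$, weighted by the fundamental solution of the Stokes
system. The use of a fundamental solution as a weight goes back to Maz'ya
\cite{Maz}, and the waves leaving $\gamma$ are controlled by Alinhac's ghost
weight \cite{Ali}.

The global large-data results known to us require more than finite energy.
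Masmoudi \cite{Mas} proved global well-posedness in the plane for $u_0\in L^2$
and $E_0,B_0\in H^s$ with $s>0$. Ars\'enio and Gallagher \cite{AG} obtained
bounds in this class which are uniform in the speed of light. For fields in a
logarithmic refinement of $L^2$, global solutions were constructed for small
data by Ibrahim and Keraani \cite{IK} and by Germain, Ibrahim, and Masmoudi
\cite{GIM}; the latter paper also gives local solutions for large data. The
existence of finite-energy weak solutions is recorded as an open problem, also
in two dimensions, in \cite{ASR,AG}. We know of no earlier result in the energy
space itself.

Our main result, Theorem~\ref{thm}, settles the two-dimensional problem, for
fields with all three components and for a merely measurable conductivity.
Theorem~\ref{thm-heat} adds the thermal coupling. The three-dimensional problem
is not treated.

Section~\ref{sec-model} presents the model and the identities behind the proof.
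Section~\ref{sec-anal} defines weak solutions and states the results, which are
proved in Section~\ref{sec-proof}.

\section{The model and its thermodynamics}\label{sec-model}

The unknowns are the velocity $u$, the electric field $E$, and the magnetic
field $B$. They take values in $\R^3$ and depend on $t\ge0$ and $x\in\R^2$, so
that $\nabla=(\partial_1,\partial_2,0)$. We identify $\R^2$ with
$\R^2\times\{0\}$ and write $W=(E,B)$. The system reads
\begin{subequations}\label{system}\begin{align}
&\partial_tu+u{\cdot}\nabla u-\Delta u+\nabla p=j\times B,\quad \Div u=0,
&&\text{({\sf momentum balance})}\label{mom}\\
&\partial_tE-\nabla{\times}B=-j,\quad\partial_tB+\nabla{\times}E=0,\quad\Div B=0,
&&\text{({\sf Maxwell equations})}\label{max}\\
&j=\sigma(E+u\times B),&&\text{({\sf Ohm's law})}\label{ohm}
\end{align}\end{subequations}
with $(u,E,B)(0)=(u_0,E_0,B_0)$. The viscosity and the speed of light have been
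set to $1$, which can always be achieved by rescaling.

Let $\|\cdot\|$ be the norm of $L^2(\R^2)$. Testing \eqref{mom} by $u$ and
\eqref{max} by $W$ formally gives the {\it energy balance}
\begin{equation}\label{energy}
\En(t)+\int_0^t\Di\dd\tau=\En(0),\qquad
\En=\tfrac12\|u\|^2+\tfrac12\|W\|^2,\qquad
\Di=\|\nabla u\|^2+\int_{\R^2}\frac{|j|^2}\sigma\dd x .
\end{equation}

Two pointwise identities will be essential. For a unit vector $e\in\R^2$, put
$g=E+e\times B$. Ohm's law says that $(u-e)\times B=j/\sigma-g$. Hence the power
of the Lorentz force in the frame moving with velocity $e$ is
\begin{equation}\label{boost}
(u-e)\cdot(j\times B)=j\cdot g-\frac{|j|^2}\sigma .
\end{equation}
The same vector $g$ appears in the flux of electromagnetic energy through the
planes $x\cdot e-t={\rm const}$, namely
\begin{equation}\label{null}
\tfrac12|W|^2-e\cdot(E\times B)=\tfrac12|g|^2+\tfrac12(e\cdot B)^2 .
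\end{equation}

If the dissipated energy is retained as heat, the temperature $\theta\ge0$ obeys
\begin{equation}\label{heat}
\partial_t\theta+u{\cdot}\nabla\theta-\varkappa\Delta\theta=\xi:=
2|{\rm sym}\nabla u|^2+\frac{|j|^2}\sigma,\qquad
\sigma=\hat\sigma(\theta),\qquad\theta(0)=\theta_0,
\end{equation}
with a constant $\varkappa>0$. Since $\int\xi\dd x=\Di$, the {\it total energy}
$\En+\int\theta\dd x$ is formally conserved, and $\xi\ge0$ expresses the second
law.

\begin{remark}[{\sl Concentrated beams}]
A thin beam travelling in the direction $e$ has $g\approx0$. By \eqref{boost},
it cannot do work on the relative velocity $u-e$. Although the beam acts almost
like a point force, it therefore does not produce the logarithmically large
velocity that a prescribed point force would.
\end{remark}

\section{Existence and uniqueness of weak solutions}\label{sec-anal}

Fix $T>0$ and let $I=[0,T]$ and $Q=I\times\R^2$. We write $H^1_{\rm div}$ for
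the solenoidal fields in $H^1$, $\mathbb P$ for the Leray projection, and $D$
for the unit disc. Let $S_m$, $m\ge0$, be the Fourier multiplier with symbol
$\chi(2^{-m}k)$, where $\chi$ is smooth and radial, equals $1$ for $|k|\le1$,
and vanishes for $|k|\ge2$. We put $\Delta_0=S_0$ and $\Delta_m=S_m-S_{m-1}$.
The assumptions are
\begin{subequations}\label{ass}\begin{align}
&u_0,E_0,B_0\in L^2(\R^2)^3,\qquad\Div u_0=\Div B_0=0,\label{ass-data}\\
&\sigma:Q\to[\sigma_0,\sigma_1]\ \text{ measurable},\qquad
0<\sigma_0\le\sigma_1<\infty.\label{ass-sigma}
\end{align}\end{subequations}

\begin{definition}[Weak solution]\label{def}
A triple $(u,E,B)$ is a {\em weak solution} of \eqref{system} if it is weakly
continuous from $I$ to $L^2$, attains the initial data, and has the following
properties.
\begin{itemize}
\item[\rm(i)] $u\in L^2(I;H^1_{\rm div})$, and the current defined by
\eqref{ohm} belongs to $L^2(Q)^3$.
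\item[\rm(ii)] The Maxwell equations \eqref{max} hold in distributions.
\item[\rm(iii)] For every solenoidal $v\in H^2(\R^2)^3$, in distributions on
$(0,T)$,
\[
\frac{\rm d}{{\rm d}t}\int u\cdot v\dd x
+\int(u{\cdot}\nabla u)\cdot v+\nabla u:\nabla v\dd x=\int(j\times B)\cdot v\dd x .
\]
\item[\rm(iv)] $\En(t)+\int_0^t\Di\dd\tau\le\En(0)$ for all $t\in I$.
\end{itemize}
\end{definition}

\begin{theorem}[Existence and uniqueness]\label{thm}
Under \eqref{ass}, there is exactly one weak solution of \eqref{system}. It
belongs to $C(I;L^2)$ and satisfies the energy equality \eqref{energy} for all
$t\in I$. Moreover, $j\times B\in L^2(s,T;H^{-1})$ for every $s>0$.
\end{theorem}

As $T$ is arbitrary, the solution is global.

\begin{theorem}[Thermal coupling]\label{thm-heat}
Assume \eqref{ass-data}, let $0\le\theta_0\in L^1(\R^2)$, and let
$\hat\sigma:[0,\infty)\to[\sigma_0,\sigma_1]$ be continuous. Then there are
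$0\le\theta\in L^\infty(I;L^1)\cap L^{3/2}(Q)$ and a weak solution of
\eqref{system} with $\sigma=\hat\sigma(\theta)$ such that \eqref{heat}, with its
initial condition, holds in distributions. The total energy equals
$\En(0)+\int\theta_0\dd x$ for a.e.\ $t$.
\end{theorem}

We shall use the following classical facts.
\begin{itemize}
\item[(F1)] If $v\in L^2(s,t;H^1_{\rm div})$ and
$\partial_tv\in L^2(s,t;(H^1_{\rm div})^*)$, then $v$ is continuous in $L^2$ and
$\frac{\rm d}{{\rm d}t}\|v\|^2=2\langle\partial_tv,v\rangle$
\cite[Lemma III.1.2]{Tem}. The same proof gives
$\frac{\rm d}{{\rm d}t}\int v\cdot\M v=2\langle\partial_tv,\mathbb P\M v\rangle$
for every symmetric operator $\M$ that is bounded on $L^2$ and on $H^1$.
\item[(F2)] One has $\|v\|_{L^4}^2\le C\|v\|\,\|\nabla v\|$. The planar
Navier--Stokes equations with initial datum in $L^2$ and force in $L^2(Q)$ have
a unique Leray solution, which is locally Lipschitz in $C(I;L^2)$ with respect to
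the force in $L^1(I;L^2)$; see \cite[Ch.~III]{Tem}.
\item[(F3)] For $L^2$ data and a current in $L^2(Q)$, the system \eqref{max} has
a unique solution. It lies in $C(I;L^2)$, is given by Duhamel's formula, and
satisfies $\frac{\rm d}{{\rm d}t}\|W\|^2=-2\int j\cdot E$. For zero current,
$B(t)=\cos(t|\nabla|)B_0-|\nabla|^{-1}\sin(t|\nabla|)\nabla{\times}E_0$.
\end{itemize}

\section{Galerkin approximation, stability, convergence}\label{sec-proof}

We discretize only the Maxwell equations, so that \eqref{boost} remains exact.
Let $J_n$ be the orthogonal projection onto the frequencies $|k|\le n$, and let
$\sigma_n$ satisfy \eqref{ass-sigma}. The approximate problem consists of
\eqref{mom}, of \eqref{ohm} with $\sigma_n$ in place of $\sigma$, and of
\begin{equation}\label{gal}
\partial_tE-\nabla{\times}B=-J_nj,\qquad\partial_tB+\nabla{\times}E=0,
\qquad(u,W)(0)=(u_0,J_nW_0).
\end{equation}
Throughout, $C$ and $c$ are positive constants that depend only on $T$,
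$\sigma_0$, $\sigma_1$, and a bound for the initial energy.

\begin{proposition}[Approximate solutions]\label{prop-gal}
The approximate problem has a unique solution $(u_n,W_n,j_n)$ on $I$. It
satisfies $W_n=J_nW_n$, $j_n\times B_n\in L^2(Q)^3$, and the energy equality
\eqref{energy} with $\sigma_n$.
\end{proposition}

\begin{proof}
On the range of $J_n$ one has $\|B\|_{L^\infty}\le Cn\|B\|$. Thus $j$ and
$j\times B$ are locally Lipschitz $L^2$-valued functions of
$(u,W)\in L^2\times J_nL^2$. By (F2) and (F3), the contraction principle gives a
solution on an interval whose length depends only on $n$ and on the energy.
Since $\int J_nj\cdot E=\int j\cdot E$, the equality \eqref{energy} holds, and
the solution extends to $I$.
\end{proof}

We next construct the test function for the estimate along rays. For
$y\in\R^2$ write $r=|y|$ and $\hat y=y/r$. Let $\bar w(r)$ be the mean of $w$
over the circle of radius $r$, and $\tilde w=w-\bar w$. Let
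$K=\hat y\otimes\hat y-\frac12\mathbb I$ act on the planar part $w_\parallel$ of
$w$, and by zero on the third component.

For $0<\varepsilon\le1/4$, choose a smooth $\kappa:(0,\infty)\to[0,1]$ which is
supported in $[\varepsilon,1]$, is nondecreasing on
$[\varepsilon,2\varepsilon]$, equals $1$ on $[2\varepsilon,1/2]$, and satisfies
$|\kappa'|\le C/r$. Put
\[
\Lambda(r)=\int_r^\infty\frac{\kappa(\rho)}\rho\dd\rho,\qquad
\phi=\Lambda-\frac\kappa2,\qquad
\M w=\phi w+\kappa\big(K\bar w+\overline{Kw}\big).
\]
Then $\Lambda\le\log_+(1/r)$, and $\Lambda$ differs from
$\log_+(1/\max(r,\varepsilon))$ by at most $C$. The operator $\M$ is symmetric,
takes values supported in $\overline D$, and is bounded on $L^2$ and $H^1$ for
fixed $\varepsilon$. On constant planar vectors it acts as the truncated
Stokeslet $\phi\,\mathbb I+\kappa K$.

\begin{lemma}[The test operator]\label{lem-M}
Let $w\in H^1_{\rm loc}(\R^2)^3$ with $\Div w=0$ and $\nabla w\in L^2$, and set
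$N=\|w\|_{L^2(D)}+\|\nabla w\|$. With constants independent of $\varepsilon$,
\begin{subequations}\begin{align}
&|\M w-\phi w|+|\nabla\Delta^{-1}\Div\M w|\le CN(1+\Lambda)^{1/2}
\quad\text{a.e.\ on }\R^2,\label{M1}\\
&\int\nabla w:\nabla\M w\dd y\ge\int\Lambda|\nabla w|^2\dd y+A-CN^2,\qquad
A:=\int_\varepsilon^{2\varepsilon}\kappa'|\bar w|^2\dd r,\label{M2}\\
&\Big|\int\phi\,(w{\cdot}\nabla w)\cdot w\dd y\Big|\le C\|w\|_{L^2(D)}N^2.
\label{M3}
\end{align}\end{subequations}
\end{lemma}

\begin{proof}
Put $h=\overline{Kw}$. Since $\overline K=0$, one has $h=\overline{K\tilde w}$.
The Poincar\'e inequality on circles and the bound
$|h|^2\le2\int|h||h'|\dd r$ give
\begin{equation}\label{hardy}
\|\tilde w/r\|+\|h/r\|+\|h'\|+\|\bar w'\|+\sup_r|h|\le C\|\nabla w\| .
\end{equation}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{logmean}
|\bar w(r)-\bar w(\rho)|\le|\log(r/\rho)|^{1/2}\|\nabla w\| .
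\end{equation}
Multiplying $\Div w=0$ by $\hat y$ and averaging over circles, we find
\begin{equation}\label{moment}
h'+\tfrac12\bar w_\parallel'+\frac{2h}r=0 .
\end{equation}

{\it Proof of \eqref{M1}.} The bound for $\M w-\phi w$ follows from
\eqref{hardy} and \eqref{logmean}. Next,
$\Div(\kappa K\bar w)=\frac12\hat y\cdot(\kappa\bar w)'+\kappa\,\hat y\cdot\bar w/r$
and $\phi'=-\kappa/r-\kappa'/2$. Together with \eqref{moment}, this yields
\[
q:=\Div\M w=\phi'\,\hat y\cdot\tilde w+(\kappa'-2\kappa/r)\,\hat y\cdot h .
\]
The mean $\bar w$ has cancelled. Hence $q$ is supported in
$\{\varepsilon\le r\le1\}$ and $\|q\|\le C\|\nabla w\|$. The
Sobolev--Poincar\'e inequality on the annulus $\{\rho/2<r<2\rho\}$ also bounds
the $L^4$-norm of $q$ there by $C\rho^{-1/2}\|\nabla w\|$.

Now $|\nabla\Delta^{-1}q(y)|\le C\int|q(z)|\,|y-z|^{-1}\dd z$. The region
$|z-y|<|y|/2$ contributes at most $C\|\nabla w\|$ by the $L^4$-bound. The rest
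of the disc $|z|\le2|y|$ contributes at most $C\|q\|$. The region $|z|>2|y|$
contributes at most $C(1+\Lambda(|y|))^{1/2}\|q\|$. This proves \eqref{M1}.

{\it Proof of \eqref{M2}.} We compute in polar coordinates, noting that the
second angular derivative of $K$ is $-4K$. The three terms of $\M w$ give
\begin{align*}
\int\nabla w:\nabla(\phi w)\dd y&=\int\phi|\nabla w|^2
+\phi'\tilde w\cdot\partial_r\tilde w\dd y+2\pi\int r\phi'\,\bar w\cdot\bar w'\dd r,\\
\int\nabla w:\nabla(\kappa K\bar w)\dd y
&=2\pi\int r\,h'\cdot(\kappa\bar w)'+\frac{4\kappa}r\,h\cdot\bar w\dd r,\\
\int\nabla w:\nabla(\kappa h)\dd y&=2\pi\int r\,\bar w'\cdot(\kappa h)'\dd r .
\end{align*}
By \eqref{hardy}, their sum differs by at most $C\|\nabla w\|^2$ from
\[
\int\Lambda|\nabla w|^2\dd y+2\pi\int\bar w\cdot\Big(-\kappa\bar w'
+\frac{4\kappa h}r+r\kappa'\big(h'-\tfrac12\bar w'\big)\Big)\dd r .
\]
We insert $4h/r=-\bar w_\parallel'-2h'$ and integrate by parts. The last
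integral becomes
\[
\int\frac{\kappa'}2\big(|\bar w|^2+|\bar w_\parallel|^2\big)
+\kappa'\bar w\cdot\big(2h+rh'-\tfrac r2\bar w'\big)+2\kappa\,\bar w'\cdot h\dd r .
\]
The third term, and the contribution of $[1/2,1]$ to the first two, are bounded
by $CN^2$. On $[\varepsilon,2\varepsilon]$ the first term contributes at least
$A/2$, and the second at most $CA^{1/2}\|\nabla w\|$ in modulus. Young's
inequality gives \eqref{M2}.

{\it Proof of \eqref{M3}.} As $w\cdot\hat y$ has zero mean on each circle, the
integral equals
$-\frac12\int\phi'(w\cdot\hat y)\big(|w|^2-\overline{|w|^2}\big)\dd y$. By the
Poincar\'e inequality on circles, this is bounded by
\[
C\|w\|_{L^4(D)}\big\|\nabla|w|^2\big\|_{L^{4/3}(D)}
\le C\|w\|_{L^4(D)}^2\|\nabla w\|\le C\|w\|_{L^2(D)}N^2.\qedhere
\]
\end{proof}

A {\it ray} is a curve $\gamma(t)=x_0+te$ with $x_0,e\in\R^2$ and $|e|=1$. We
abbreviate $\mu=|\nabla u|^2+|j|^2$.

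\begin{proposition}[A-priori estimate along rays]\label{prop-ray}
For every ray $\gamma$ and every $m\ge0$, the approximate solutions satisfy
\begin{equation}\label{ray}
\int_0^T\sqrt t\,\Big(|S_mu(t,\gamma(t))|^2
+\int_{\R^2}\log_+\frac1{|x-\gamma(t)|}\;\mu(t,x)\dd x\Big)\dd t\le C,
\end{equation}
with $C$ independent of $n$, $m$, and $\gamma$.
\end{proposition}

\begin{proof}
We omit the index $n$ and put $y=x-\gamma(t)$. Let
$\Theta(s)=\int_{-\infty}^s\log_+(1/|s'|)\dd s'$, so that $0\le\Theta\le2$. We
multiply Poynting's identity
\[
\partial_t\tfrac12|W|^2+\Div(E\times B)=-J_nj\cdot E
\]
by $\Theta(y\cdot e)$ and integrate over $Q$. Since
$\partial_t(y\cdot e)=-1$, identity \eqref{null} gives
\begin{equation}\label{ghost}
\int_Q\Lambda(|y|)|g|^2\dd x\dd t\le\int_Q\Theta'(y\cdot e)|g|^2\dd x\dd t
\le4\Big(\En(0)+\int_0^T\|j\|\,\|E\|\dd t\Big)\le C .
\end{equation}

In the variables $(t,y)$, the field $w=u-e$ solves the Navier--Stokes equations
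with force $f=j\times B$. We have $\|w\|_{L^2(D)}\le C$, and so
$N\le C+\|\nabla u\|$. By (F1) we may test with
$\mathbb P\M w=\M w-\nabla\Delta^{-1}\Div\M w$. The fields $\Delta w$ and
$w{\cdot}\nabla w-u{\cdot}\nabla u=-e{\cdot}\nabla u$ are solenoidal. Therefore
\begin{align*}
\frac12\frac{\rm d}{{\rm d}t}\int w\cdot\M w+\int\nabla w:\nabla\M w
={}&\int\phi\,w\cdot f-\int\phi\,(w{\cdot}\nabla w)\cdot w\\
&+\int(f-w{\cdot}\nabla w)\cdot(\M w-\phi w)\\
&-\int(f-u{\cdot}\nabla u)\cdot\nabla\Delta^{-1}\Div\M w .
\end{align*}
By \eqref{boost}, the first term on the right is at most
\[
-\frac1{2\sigma_1}\int\Lambda|j|^2+\frac{\sigma_1}2\int\Lambda|g|^2+C(1+\|j\|^2).
\]
The second is at most $CN^2$ by \eqref{M3}. By \eqref{M1} and the energy bound,
the last two together are at most
\[
CN\int\big(|j||B|+(|u|+1_D)|\nabla u|\big)(1+\Lambda)^{1/2}
\le CN\Big(\int(1+\Lambda)\mu\Big)^{1/2}.
\]
Using \eqref{M2} and Young's inequality, we arrive at
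\begin{equation}\label{weighted}
\frac12\frac{\rm d}{{\rm d}t}\int w\cdot\M w+c\int\Lambda\mu+A
\le C\Big(1+\int\mu+\int\Lambda|g|^2\Big).
\end{equation}
The right-hand side is bounded in $L^1(I)$ by \eqref{energy} and \eqref{ghost}.

Since $\Lambda\ge0$ and $\|\Lambda\|_{L^4}\le C$, we also have
\[
-C\le\int w\cdot\M w\le C\|w\|_{L^{8/3}(D)}^2\le C(1+\|\nabla u\|^{1/2}).
\]
The product of the last expression with $t^{-1/2}$ is bounded in $L^1(I)$ by
H\"older's inequality. Multiplying \eqref{weighted} by $\sqrt t$ and integrating
thus gives
\[
\int_0^T\sqrt t\,\Big(A+\int\Lambda\mu\Big)\dd t\le C
\quad\text{uniformly in }\varepsilon .
\]
Letting $\varepsilon\to0$, we obtain the bound for the second term in
\eqref{ray}. For the first term, take $\varepsilon=2^{-m}$ with $m\ge2$. The
kernel of $S_m$ is radial and has integral $1$, so \eqref{logmean} gives
$|S_mu(t,\gamma(t))-e-\bar w(r)|\le C\|\nabla u\|$ for
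$r\in[\varepsilon,2\varepsilon]$. Hence
$|S_mu(t,\gamma(t))|^2\le C(A+1+\|\nabla u\|^2)$. For $m\le1$ the energy bound
suffices.
\end{proof}

We now turn \eqref{ray} into an estimate for products with waves. Bounds of a
weighted $L^2$-norm by the integrals of the weight along rays are known as
Mizohata--Takeuchi inequalities, and they can fail for general weights
\cite{Cai}. Our weights are logarithmic, so they do not distinguish the
wavelength $2^{-m}$ from the width $2^{-m/2}$ of a wave packet. This is what
makes the next lemma work. Its proof uses Bony's paraproduct \cite{Bon} and the
angular decomposition of \cite{SSS}.

\begin{lemma}[Products with waves]\label{lem-wave}
Let $u$ and $j$ be bounded by $C$ in $L^2(I;H^1)$ and $L^2(Q)$, respectively,
and satisfy \eqref{ray} for all rays and all $m$. Let $W^*=(E^*,B^*)$ be any
solution of \eqref{max} with $L^2$ data and a current $j^*\in L^2(Q)^3$. Then,
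for $0<s<t\le T$,
\begin{equation}\label{wave}
\big\||u||B^*|\big\|_{L^2(s,t;L^2)}+\big\||j||B^*|\big\|_{L^2(s,t;H^{-1})}
\le C\Big(s^{-1/4}\|W^*(0)\|+\int_0^t\tau^{-1/4}\|j^*\|\dd\tau\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $G>0$ be the kernel of $(1-\Delta)^{-1}$. By symmetry,
\[
\big\||j||b|\big\|_{H^{-1}}^2=\iint G(x-z)\,|j||b|(x)\,|j||b|(z)\dd x\dd z
\le\int(G*|j|^2)|b|^2\dd x .
\]
In view of (F3) and Minkowski's inequality, it is therefore enough to prove, for
$b(t)=e^{\pm i(t-s)|\nabla|}b_0$, that
\begin{equation}\label{free}
\int_s^T\!\!\int\big(|u|^2+G*|j|^2\big)|b|^2\dd x\dd t\le Cs^{-1/2}\|b_0\|^2 .
\end{equation}

{\it Step 1: reduction to band-limited weights.} Choose $\psi$ comparable to
$(1+|x|)^{-4}$ with spectrum in the unit disc. For instance, convolve
$(1+|x|)^{-4}$ with a nontrivial nonnegative Schwartz function having such a
spectrum. Put
\[
\mu_l=\psi(2^l\cdot)*\mu,\qquad U_m=\sum_{l=0}^m\mu_l,\qquad
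m'=\lceil m/2\rceil,\qquad V_m=|S_{m'}u|^2+U_{m'} .
\]
We have $G\le C\sum_l\psi(2^l\cdot)\le C(1+\log_+(1/|\cdot|))$. So \eqref{ray}
implies
\begin{equation}\label{Vray}
\int_s^TV_m(t,\gamma(t))\dd t\le Cs^{-1/2}\quad\text{for every ray }\gamma .
\end{equation}
The spectrum of $V_m(t,\cdot)$ lies in $\{|k|\le2^{m/2+3}\}$. Since
$\mu_{l_2}\le C\mu_{l_1}$ for $l_2\ge l_1$, we also have
\begin{equation}\label{double}
m\,\mu_{m'}+U_m\le CU_{m'} .
\end{equation}
We claim that, at a.e.\ fixed time,
\begin{equation}\label{static}
\int\big(|u|^2+G*|j|^2\big)|b|^2\le C\big(\|u\|_{H^1}^2+\|j\|^2\big)\|b\|^2
+C\sum_{m\ge6}\int V_m|\Delta_mb|^2 .
\end{equation}

Indeed, let $\beta_l=2^{-l}\|S_{l+5}b\|_{L^\infty}$. By the inequalities of
Bernstein and Young, $\sum_l\beta_l^2\le C\|b\|^2$, and the same holds with
$S_{\max(l+2,5)}$ in place of $S_{l+5}$. Componentwise,
\[
ub=\sum_{m\ge6}S_{m-3}u\,\Delta_mb+\sum_{l\ge0}\Delta_lu\,S_{\max(l+2,5)}b .
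\]
The second sum has $L^2$-norm at most $C\|u\|_{H^1}\|b\|$. The terms of the
first sum have spectra in dyadic annuli, so they are almost orthogonal.
Moreover, $S_{m-3}u-S_{m'}u$ is the convolution of $\nabla u$ with a kernel
bounded by $C(|x|+2^{-m})^{-1}(1+2^{m'}|x|)^{-3}$. The Cauchy--Schwarz
inequality gives $|S_{m-3}u-S_{m'}u|^2\le Cm\,\mu_{m'}$. By \eqref{double},
$|S_{m-3}u|^2\le CV_m$, which proves the claim for $|u|^2$.

For the other weight, $G*|j|^2\le C\sum_l\mu_l$. We split
$b=S_{l+5}b+\sum_{m\ge l+6}\Delta_mb$ and use that $\mu_l$ has spectrum in
$\{|k|\le2^l\}$ and integral $C4^{-l}\|\mu\|_{L^1}$. This gives
\[
\int\mu_l|b|^2\le C\beta_l^2\|\mu\|_{L^1}+C\sum_{m\ge l+6}\int\mu_l|\Delta_mb|^2 .
\]
Summation over $l$ and \eqref{double} complete the proof of \eqref{static}.

{\it Step 2: a single frequency.} Fix $m\ge6$ and split
$\Delta_mb=\sum_\omega b_\omega$ orthogonally into frequency sectors with axes
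$\omega$ and aperture comparable to $2^{-m/2}$. By the spectral localization of
$V_m$, for each $\omega$ the integral
$\int V_mb_\omega\cdot\overline{b_{\omega'}}$ vanishes for all but a bounded
number of $\omega'$. Hence
\[
\int V_m|\Delta_mb|^2\le C\sum_\omega\int V_m|b_\omega|^2 .
\]
On a slightly enlarged sector, write
$k=2^mk_1\omega+2^{m/2}k_2\omega^\perp$. The function $|k|-\omega\cdot k$ has
derivatives in $(k_1,k_2)$ bounded uniformly in $m$. Integration by parts shows
that $b_\omega(t)$ is the convolution of $b_\omega(s)$ with a kernel bounded by
$P_\omega(x\pm(t-s)\omega)$, where
\[
P_\omega(x)=C2^{3m/2}\big(1+2^m|x\cdot\omega|+2^{m/2}|x\cdot\omega^\perp|\big)^{-3},
\qquad\|P_\omega\|_{L^1}\le C .
\]
By the Cauchy--Schwarz inequality and \eqref{Vray},
\begin{align*}
\int_s^T\!\!\int V_m|b_\omega|^2\dd x\dd t
&\le C\iint|b_\omega(s,z)|^2P_\omega(y)
\int_s^TV_m\big(t,z+y\mp(t-s)\omega\big)\dd t\dd y\dd z\\
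&\le Cs^{-1/2}\|b_\omega(s)\|^2 .
\end{align*}
We sum over $\omega$ and $m$ and use \eqref{static} to obtain \eqref{free}.
\end{proof}

If $|f|\in H^{-1}$, then $f\cdot v$ is integrable for every $v\in H^1$, and its
integral equals $\langle f,v\rangle$. This follows by approximating $|v|$ with
nonnegative test functions, and it applies to the products in \eqref{wave}. We
can now carry out the argument of \cite[Proposition~4.2]{RS}.

\begin{proposition}[Convergence of the approximation]\label{prop-conv}
Let $\sigma_n\to\sigma$ a.e.\ on $Q$. Along a subsequence,
\begin{equation}\label{strong}
(u_n,W_n)(t)\to(u,W)(t)\ \text{ in }L^2\ \text{ for all }t\in I,\qquad
(\nabla u_n,j_n)\to(\nabla u,j)\ \text{ in }L^2(Q).
\end{equation}
The limit is a weak solution. It satisfies \eqref{ray} and has the further
properties listed in Theorem~\ref{thm}.
\end{proposition}

\begin{proof}
The forces $f_n=j_n\times B_n$ are bounded in $L^2(I;L^1)$. By the energy bound
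and the equations, a subsequence of $(u_n,W_n)$ converges to some $(u,W)$ weakly
in $L^2$, uniformly in time. We may also assume that
$(\nabla u_n,j_n)\rightharpoonup(\nabla u,j)$ in $L^2(Q)$ and that $u_n\to u$ in
$L^2_{\rm loc}(Q)$. Thus \eqref{max} and \eqref{ohm} hold in the limit. So does
\eqref{ray}, by weak lower semicontinuity. Weak continuity and
$\En(s)\le\En(0)$ imply that $\En(s)\to\En(0)$ as $s\to0$. We write $\delta u$,
$\delta W$, $\delta B$, $\delta j$ for $u_n-u$ and so on.

{\it Step 1: the dual estimate.} By Proposition~\ref{prop-ray} and
Lemma~\ref{lem-wave}, $f_n$ is bounded in $L^2(s,T;H^{-1})$ for every $s>0$. Let
$f$ be a weak limit. Then $u$ solves \eqref{mom} with the force $f$, which is
not yet identified. In particular,
$\partial_tu\in L^2(s,T;(H^1_{\rm div})^*)$.

{\it Step 2: the chain rule.} By (F1), (F3), and Ohm's law,
\[
\En(t)+\int_s^t\Di\dd\tau-\En(s)
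=\int_s^t\Big(\langle f,u\rangle+\int j\cdot(u\times B)\dd x\Big)\dd\tau .
\]
We have $\langle f_n,u\rangle=-\int j_n\cdot(u\times B_n)\dd x$.
Lemma~\ref{lem-wave}, now applied to the limit pair $(u,j)$, bounds
$u\times B_n$ in $L^2(s,T;L^2)$. Hence $u\times\delta B\rightharpoonup0$ in that
space. Expanding the product and then letting $s\to0$, we obtain
\begin{equation}\label{defect}
\mathscr A(t):=\En(0)-\En(t)-\int_0^t\Di\dd\tau
=\lim_{s\to0}\lim_{n\to\infty}\int_s^t\!\!\int\delta j\cdot(u\times\delta B)\dd x\dd\tau .
\end{equation}

{\it Step 3: strong monotonicity.} The energy equality for the approximations
and the weak convergences give
\begin{equation}\label{defect2}
\mathscr A(t)=\lim_{n\to\infty}\Big(\tfrac12\|\delta u(t)\|^2+\tfrac12\|\delta W(t)\|^2
+\int_0^t\!\!\int|\nabla\delta u|^2+\frac{|\delta j|^2}{\sigma_n}\dd x\dd\tau\Big).
\end{equation}
Let $d(t)=\limsup_n\|\delta j\|_{L^2(0,t;L^2)}$, so that
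$d(t)^2\le\sigma_1\mathscr A(t)$. Suppose that $d(t_0)=0$, which is true for
$t_0=0$. The field $\delta W$ solves \eqref{max} with initial data tending to
$0$ and with the current $J_nj_n-j=J_n\delta j+(J_nj-j)$. For $t>t_0$,
estimate \eqref{wave} therefore gives
\[
\limsup_{n\to\infty}\|u\times\delta B\|_{L^2(s,t;L^2)}
\le C\Big(\int_{t_0}^t\tau^{-1/2}\dd\tau\Big)^{1/2}d(t)\le C(t-t_0)^{1/4}d(t),
\]
with $C$ independent of $s$. By \eqref{defect},
$\mathscr A(t)\le C(t-t_0)^{1/4}d(t)^2$. Hence $d(t)=\mathscr A(t)=0$ for
$t_0\le t\le t_0+c$. Finitely many such steps cover $I$.

Now \eqref{defect2} gives \eqref{strong}. It follows that $f=j\times B$, so the
limit is a weak solution. The identity $\mathscr A=0$ is the energy equality.
Together with weak continuity, it implies continuity in $L^2$.
\end{proof}

The choice $\sigma_n=\sigma$ proves the existence part of Theorem~\ref{thm}. The
next result completes its proof.

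\begin{proposition}[Uniqueness]\label{prop-uniq}
Let $(u,W,j)$ be the solution from Proposition~\ref{prop-conv}. Every weak
solution $(u^*,W^*,j^*)$ with the same data coincides with it.
\end{proposition}

\begin{proof}
Let $0<s<t\le T$. On $(s,t)$, we test the momentum equation of $u^*$ by $S_mu$,
test that of $u$ by $S_mu^*$, add the results, and let $m\to\infty$. The
convective and viscous terms converge by (F2), and
$j\times B\in L^2(s,T;H^{-1})$. The remaining term is
$-\int_s^t\!\int j^*\cdot(S_mu\times B^*)$. Applying \eqref{wave} to the spatial
translates of $B^*$ shows that $S_mu\times B^*$ is bounded in $L^2(s,T;L^2)$.
Hence it converges weakly there to $u\times B^*$.

We now write $\delta u=u^*-u$, and similarly for the other fields. Adding the
identity $\frac{\rm d}{{\rm d}t}\int W^*\cdot W=-\int(j^*\cdot E+j\cdot E^*)$
from (F3) and using Ohm's law, we get
\begin{align*}
\Big[\int u^*\cdot u+W^*\cdot W\dd x\Big]_s^t
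=\int_s^t\!\!\int\Big(&-2\nabla u^*:\nabla u-\frac{2j^*\cdot j}\sigma
+(\delta u{\cdot}\nabla u)\cdot\delta u\\
&-\delta j\cdot(u\times\delta B)-\delta u\cdot(j\times\delta B)\Big)\dd x\dd\tau .
\end{align*}
Since $\delta W(0)=0$, estimate \eqref{wave} gives, uniformly in $s$,
\begin{equation}\label{diffwave}
\|u\times\delta B\|_{L^2(s,t;L^2)}+\|j\times\delta B\|_{L^2(s,t;H^{-1})}
\le C\int_0^t\tau^{-1/4}\|\delta j\|\dd\tau .
\end{equation}
We may thus let $s\to0$. Subtracting the result from the sum of the two energy
inequalities yields
\begin{align*}
\tfrac12\|\delta u(t)\|^2+\int_0^t\!\!\int|\nabla\delta u|^2
+\frac{|\delta j|^2}\sigma\dd x\dd\tau
\le\int_0^t\!\!\int\Big(&\delta j\cdot(u\times\delta B)+\delta u\cdot(j\times\delta B)\\
&-(\delta u{\cdot}\nabla u)\cdot\delta u\Big)\dd x\dd\tau .
\end{align*}
Suppose that the solutions agree on $[0,t_0]$, and put
\[
R=\sup_{[t_0,t]}\|\delta u\|^2+\int_{t_0}^t\|\nabla\delta u\|^2+\|\delta j\|^2\dd\tau .
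\]
By \eqref{diffwave} and (F2),
\[
R\le C\big((t-t_0)^{1/4}+\|\nabla u\|_{L^2(t_0,t;L^2)}\big)R .
\]
Hence $R=0$ if $t-t_0$ is below a positive number independent of $t_0$, and then
$\delta W=0$ on $[t_0,t]$ by (F3). Starting from $t_0=0$, we cover $I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-heat}]
Put $\theta_n=0$ for $t<0$ and $\sigma_n(t)=\hat\sigma(\theta_n(t-1/n))$. On
successive intervals of length $1/n$, we first solve the approximate problem of
Proposition~\ref{prop-gal}. We then solve the linear equation
\[
\partial_t\theta_n+u_n{\cdot}\nabla\theta_n-\varkappa\Delta\theta_n=\min(\xi_n,n),
\qquad\theta_n(0)=\min(\theta_0,n),
\]
where $\xi_n$ is the heat source in \eqref{heat} formed with $u_n$, $j_n$, and
$\sigma_n$. The data lie in $L^1\cap L^\infty$, and $u_n\in L^4(Q)$ is
solenoidal. So there is a solution $0\le\theta_n\in L^2(I;H^1)$. It is bounded in
$L^\infty(I;L^1)$, because $\int_Q\xi_n\le\En(0)$.

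Following \cite{BG} and \cite[Lemma~4.3]{RS}, we test by
$1-(1+\theta_n)^{-1/2}$. This bounds $\nabla z_n$ in $L^2(Q)$, where
$z_n=(1+\theta_n)^{1/4}-1$. The functions $z_n$ are also bounded in
$L^\infty(I;L^1\cap L^4)$, and
$\|z_n\|_{L^6}^6\le C\|z_n\|_{L^4}^4\|\nabla z_n\|^2$. Since
\[
\theta_n\le C(z_n+z_n^4),\qquad|\nabla\theta_n|=4(1+z_n)^3|\nabla z_n|,
\]
we find that $\theta_n$ is bounded in $L^{3/2}(Q)$ and $\nabla\theta_n$ in
$L^1_{\rm loc}(Q)$. By the equation and the Aubin--Lions lemma \cite{Sim}, a
subsequence of $\theta_n$ converges in $L^1_{\rm loc}(Q)$ to some $\theta$. The
delayed functions have the same limit, so we may assume that
$\sigma_n\to\hat\sigma(\theta)$ a.e.

Proposition~\ref{prop-conv} now applies. By \eqref{strong}, $\xi_n\to\xi$ in
$L^1(Q)$ and $u_n\to u$ in $L^3(Q)$. Therefore \eqref{heat} holds in the limit.
As $\theta$ and $u\theta$ are integrable on $Q$, we may test it with spatial
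cut-offs tending to $1$. This gives
$\int\theta(t)\dd x=\int\theta_0\dd x+\int_0^t\Di\dd\tau$ for a.e.\ $t$. Adding
\eqref{energy} proves the conservation of total energy.
\end{proof}

\begin{remark}[{\sl Role of the dimension}]
In the plane the Stokeslet is logarithmic. This is used three times: the weight
is integrable across the planes in \eqref{ghost}, its matrix part $K$ is
bounded, and it has the doubling property \eqref{double}. None of these
properties holds for the three-dimensional Stokeslet.
\end{remark}

\end{document}
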